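\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[all]{xy}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\AAA}{\mathbb{A}^1}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\Ho}{\mathcal{H}}
\newcommand{\Lst}{L^{\mathrm{st}}}
\newcommand{\Ch}{\mathrm{C}}
\newcommand{\BGL}{\mathrm{BGL}}
\newcommand{\BSL}{\mathrm{BSL}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Mot}{\mathrm{Mot}}
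\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\Sec}{\mathrm{Sec}}
\newcommand{\Sm}{\mathrm{Sm}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator*{\colim}{colim}

\title[Vector bundles on projective varieties]{Motivic representability of vector bundles\\ on projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety of dimension $n$ over a field of characteristic zero. We show that for $r\ge 2n+3$ the moduli stack of rank $r$ vector bundles on $X$ with fixed determinant is $\AAA$-weakly equivalent to the corresponding motivic mapping space into $\BGL_r$. Thus every motivic vector bundle of such a rank has an $\AAA$-contractible space of algebraic structures, and passing to a Jouanolou device does not change the homotopy type of the moduli stack. The main tool is an h-principle which compares algebraic and motivic sections of positive vector bundles on projective varieties of any dimension.
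\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth variety over a field $k$, and let $[X,\BGL_r]^{\AAA}$ denote the set of maps from $X$ to $\BGL_r$ in the homotopy category of Morel and Voevodsky \cite{MV}. Its elements are called motivic vector bundles of rank $r$.

We recall how they are described. If $X$ is affine, the representability theorem of Morel, Schlichting, and Asok--Hoyois--Wendt \cite{Mor12,AHW1} identifies them with algebraic vector bundles. It even identifies the whole mapping space with the motivic homotopy type of the stack of bundles on $X$. If $X$ is projective, one applies this theorem to a Jouanolou device, that is, to a vector bundle torsor $J\to X$ with affine total space. The resulting description is in terms of bundles on $J$. It does not say how motivic bundles are related to bundles on $X$ itself. The purpose of this paper is to determine that relation when the rank is large.

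The same issue arises for maps $\bbP^1\to\bbP^1$. Cazanave \cite{Caz} shows that the naive homotopy classes of pointed morphisms form a monoid whose group completion is the group of motivic classes. Barth, Hornslien, Quick, and Wilson \cite{BHQW} realize this group completion by morphisms from the Jouanolou device. For vector bundles, Asok and Fasel ask whether every bundle on $J$ descends to $X$ \cite[Question 5.1.1]{AF}. This holds for curves, and Asok, Fasel, and Hopkins have announced it for surfaces over infinite fields and threefolds over algebraically closed fields \cite{AFH}. The analogue of a naive homotopy is a \emph{concordance}, that is, a chain of vector bundles on $X\times\AAA$. Concordance is studied for rank two bundles on $\bbP^2$ in \cite{AKW}, and bundles on curves are classified up to concordance in \cite{HY}.

We now describe our results. From here on, $k$ has characteristic zero and $p\colon X\to\Spec k$ is smooth, projective, and geometrically connected of dimension $n\ge1$. Fix a line bundle $\calL$ on $X$. Let $\Bun_r$ be the stack whose $S$-points are rank $r$ bundles $E$ on $X\times S$ with an isomorphism $\det E\cong\calL$. Let $\Mot_r$ be the fiber over $\calL$ of the map of internal motivic mapping spaces $\Map(X,\BGL_r)\to\Map(X,\mathrm{B}\mathbb{G}_m)$. For $\calL=\calO$ this is $\Map(X,\BSL_r)$. Our first main result is the following.

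\begin{theorem}\label{thm:main}
For $r\ge 2n+3$, the classifying map $\Bun_r\to\Mot_r$ is an $\AAA$-weak equivalence.
\end{theorem}

By affine representability, it is equivalent to say that pullback from $X$ to $J$ is an $\AAA$-weak equivalence of moduli stacks. No group completion is involved, and there is no condition on the Chern classes. In degrees below $r-n$, the homotopy sheaves of $\Mot_r$ are given by the algebraic $K$-theory of $X$. In higher degrees they involve the unstable homotopy sheaves of $\BSL_r$, most of which are unknown. The theorem holds in all degrees. Its analogue for concordance classes has an elementary proof, which we give in Proposition \ref{prop:naive}. We do not claim that the bound on $r$ is optimal, and our methods say nothing about bundles of small rank.

We outline the proof. In the limit $r\to\infty$, both sides compute $K$-theory. It therefore suffices to cancel a trivial summand, coherently in families. A bundle $E$ on a projective variety need not have any sections. However, if $t$ is large, it contains $Q=\calO(-t)^{n+1}$ as a subbundle, and $Q$ surjects onto $\calO$. Since extensions split up to concordance, $E$ is concordant to a bundle with a trivial summand. To use this in families of arbitrary dimension, we need to know the homotopy type of the variety of embeddings $Q\to E$.

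This is provided by our second main result. Write $L$ for motivic localization. We call a vector space $V$ of sections of a bundle $F$ \emph{$d$-separating} if, over an algebraic closure, $V$ surjects onto $H^0(D,F)$ for every subscheme $D$ of length at most $d$.

\begin{theorem}\label{thm:h}
Let $Z_0\subseteq\bbA^\rho_k$ be a closed subscheme of codimension at least $n+3$. For every $N$ there is an integer $d$ with the following property. Let $K/k$ be a field extension, let $F$ be a vector bundle on $X_K$, and let $Z\subseteq F$ be a closed subscheme which Zariski local trivializations of $F$ identify with $Z_0\times X_K$. Let $U\subseteq H^0(X_K,F)$ be the open subscheme of sections which miss $Z$. If $H^0(X_K,F)$ is $d$-separating, then the map
\[
LU\longrightarrow p_*L(F\setminus Z)
\]
to the motivic space of sections of $F\setminus Z$ is $N$-connected.
\end{theorem}

For example, let $m\ge n+2$. Then the variety of $(m+1)$-tuples of generating sections of a very positive line bundle approximates the corresponding fiber of $\Map(X,\bbP^m)\to\Map(X,\mathrm{B}\mathbb{G}_m)$. Theorem \ref{thm:h} is a motivic counterpart of results of Segal \cite{Seg}, Mostovoy \cite{Mos}, and Aumonier \cite{Aum} on spaces of complex points.

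Its proof has three steps. In Section \ref{sec:germs} we describe the motivic sections of a highly suspended Thom space by germs along finite subschemes. This is a form of the scanning method of Segal and McDuff, and the germs are variants of Voevodsky's framed correspondences \cite{EHKSY}. Resolution of singularities enters as it does in the duality theorem of Friedlander and Voevodsky \cite{FV}. In Section \ref{sec:h} we compare germs with global sections whose points of intersection with $Z$ carry labels. We then remove the labels using the cubes of joins from Goodwillie calculus \cite{Goo}. Theorem \ref{thm:main} is proven in Section \ref{sec:bundles}. The facts about motivic localization that we use are collected in Appendix \ref{sec:appendix} and are cited as (A1)--(A5).

\section*{List of important notation}

\begin{center}
\begin{tabular}{l|l|l}
Notation & Brief description & First discussed\\ \hline
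$Z(s)$ & the preimage of $Z$ under a section $s$ & Section \ref{sec:mult}\\
$\calF_\ell$ & sections of multiplicity at most $\ell$ & Section \ref{sec:mult}\\
$c(\ell)$ & codimension of the jets of larger multiplicity & Section \ref{sec:mult}\\
$\Gamma$ & underived sections over $X\times-$ & Section \ref{sec:mult}\\
$\calG$, $\calT$ & sheaf of germs, and $F/(F\setminus Z)$ & Section \ref{sec:punctual}\\
$\calE(A)$, $\Sec(A)$ & algebraic and motivic labeled sections & Section \ref{sec:labels}\\
$\Phi(\xi)$ & algebraic structures on a motivic bundle $\xi$ & Section \ref{sec:split}\\
$\Ch(Y)$ & motivic $S^1$-suspension spectrum of $Y_+$ & Section \ref{sec:facts}\\
$L_N$ & localization at $N$-truncated motivic spaces & Section \ref{sec:trunc}
\end{tabular}
\end{center}

\section{Sheaves of germs along finite subschemes}\label{sec:germs}

Throughout, sheaves are Nisnevich sheaves, and they are evaluated on limits of smooth schemes by taking colimits. Limits and colimits of spaces are homotopy limits and colimits. Connectivity refers to stalks, and a map is $q$-connected if its fibers are $(q-1)$-connected. We write $\Ho(S)$ for the $\infty$-category of motivic spaces over $S$, and $\Sing$ for the singular construction with respect to the algebraic simplices $\Delta^\bullet$.

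In this section and the next we fix $F$ and $Z$ as in Theorem \ref{thm:h} and rename $K$ as $k$. All bounds will be independent of $F$ and of the field extension. The goal of this section is Proposition \ref{prop:scan}.

\subsection{Sections of bounded multiplicity}\label{sec:mult}

Let $\calC$ be the category of pairs $(S,W)$, where $S\in\Sm_k$ and $W$ is \'etale over $X\times S$. We only consider presheaves on $\calC$ which invert the maps $(S',W)\to(S,W)$ with $S'\to S$ \'etale. Such a presheaf is a sheaf if it is a Nisnevich sheaf in $W$ for every $S$. We set
\[
\Gamma G(S)=G(S,X\times S),\qquad \Sing G(S,W)=|G(S\times\Delta^\bullet,W\times\Delta^\bullet)|.
\]
For simplicial sheaves of sets, $\Gamma$ is applied degreewise and is not derived. A sheaf on $\Sm_X$ restricts to $\calC$ by evaluation at $W$.

Let $\calF(S,W)=H^0(W,F)$, and put $Z(s)=s^{-1}(Z)$ for $s\in\calF(S,W)$. Let $\calF_\ell\subseteq\calF$ consist of the sections of \emph{multiplicity at most $\ell$}. By this we mean that all local rings of the geometric fibers of $Z(s)\to S$ have length at most $\ell$. Thus $\calF_0$ consists of the sections which miss $Z$.

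Let $I$ be the ideal of $Z(s)$ in a local ring $(R,\mathfrak m)$ of a geometric fiber of $W\to S$ at a closed point. If $R/(I+\mathfrak m^{\ell+1})$ has length at most $\ell$, then $\mathfrak m^\ell\subseteq I$ by Nakayama's lemma. Hence $s\in\calF_\ell$ if and only if, in local coordinates, the $\ell$-jet of $s$ relative to $S$ misses a closed subset $B_\ell$ of the space of $\ell$-jets of maps $(\bbA^n,0)\to\bbA^\rho$. Let $c(\ell)$ be the codimension of $B_\ell$. It depends only on $n$, $Z_0$, and $\ell$. The next lemma is a standard argument of Tougeron.

\begin{lemma}\label{lem:toug}
The number $c(\ell)$ tends to infinity with $\ell$.
\end{lemma}
\begin{proof}
For $\ell'\ge\ell$, the set $B_{\ell'}$ is contained in the preimage of $B_\ell$. Represent a jet in $B_\ell$ by a polynomial map and add a general homogeneous map of degree $\ell+1$. Since $Z_0$ has codimension greater than $n$, the sum misses $Z_0$ on $\bbA^n\setminus 0$. So it has finite multiplicity. Applying this to one jet in each component of $B_\ell$ shows that, for large $\ell'$, no component of the preimage of $B_\ell$ lies in $B_{\ell'}$. Hence $c(\ell')>c(\ell)$.
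\end{proof}

\begin{lemma}\label{lem:general}
At a point $w\in W$ of codimension $j$, the map of stalks $(\Sing\calF_\ell)_w\to(\Sing\calF)_w$ is $(c(\ell)-j-1)$-connected.
\end{lemma}
\begin{proof}
The target is contractible. So it suffices to fill every map from the boundary of a $q$-simplex to the source, for $q<c(\ell)-j$. Let $R=\calO^h_{W,w}$. The given sections on the faces extend to a section $s$ of $F$ over $\Delta^q_R$. Choose a finite dimensional $k$-vector space $V$ of local sections of $F$ which generates the $\ell$-jets near the image of $w$ in $X$. Consider the sections $s+t_0\cdots t_q\,v$ for $v\in V$, where the $t_i$ are the barycentric coordinates.

The locus in $\Delta^q_R\times V$ where the jet lies in $B_\ell$ is disjoint from the faces. Off the faces, $V$ surjects onto the jets, so this locus has codimension at least $c(\ell)$. The closure of its image in $\Spec R\times V$ has codimension at least $c(\ell)-q>j$. Hence it does not contain the closed fiber. As $k$ is infinite, some $v\in V(k)$ avoids it over the closed point, and therefore over all of $\Spec R$. This $v$ gives the filler.
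\end{proof}

\subsection{Punctual sheaves}\label{sec:punctual}

\begin{definition}
A sheaf of pointed sets $G$ on $\calC$ is \emph{punctual} if the following hold.
\begin{enumerate}
\item The stalk $G_w$ is trivial unless $w$ is closed in its fiber over $S$.
\item For every \'etale map $W'\to W$ and $w'\mapsto w$, the map $G_w\to G_{w'}$ is injective.
\end{enumerate}
\end{definition}

The quotient sheaf $\calG=\calF_\ell/\calF_0$ is punctual. Indeed, its stalk at $w$ consists of the base point and the germs $s\in\calF_{\ell,w}$ with $w\in Z(s)$. It maps to $\calF/\calF_0$, which is the restriction of the sheaf $\calT=F/(F\setminus Z)$ on $\Sm_X$.

By (2), the set of points at which two sections of a punctual sheaf have the same germ is open. By (1), the support of a section is therefore closed and quasi-finite over $S$.

\begin{lemma}\label{lem:stalk}
Let $G$ be punctual and let $S$ be a henselian local scheme of a smooth variety. Then $\Gamma G(S)$ is the restricted product of the stalks $G_x$ at the closed points $x$ of $X\times S$. In particular, $\Gamma$ preserves stalkwise fiber sequences and $q$-connected maps of simplicial punctual sheaves.
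\end{lemma}
\begin{proof}
Every point of $X\times S$ specializes to a closed point, so a section is determined by its germs at the closed points. Its support is proper and quasi-finite over $S$, so only finitely many of these germs are nontrivial.

Conversely, represent a nontrivial germ at $x$ on a Nisnevich neighborhood $W$, with support $C$. Since $S$ is henselian, we may shrink $W$ so that $C$ is local and finite over $S$. Then $C\to X\times S$ is finite and unramified with trivial residue extension at its closed point. So it is a closed immersion. After shrinking $W$ again, $C$ is the whole preimage of its image, and the germ glues with the base point on the complement of $C$. The supports obtained from different closed points are disjoint, so finitely many germs can be glued at once.

The last assertion holds because a restricted product is a filtered colimit of finite products.
\end{proof}

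For a presheaf of complexes $M$ on $\calC$, let $R\Gamma M(S)$ be its Nisnevich hypercohomology on $X\times S$. This is a Nisnevich sheaf in $S$, and $R\Gamma$ commutes with colimits. We put $\Lambda M=\Sing R\Gamma M$.

\begin{lemma}\label{lem:cdh}
If $M$ is a simplicial punctual sheaf of abelian groups, then $\Lst\Gamma M\to\Lambda M$ is an equivalence.
\end{lemma}
\begin{proof}
We may assume that $M$ is a single sheaf. By (A5), it suffices to show that the presheaf $H^i(X\times-,M)$, for $i>0$, vanishes on every henselian valuation ring $R\supseteq k$ of finite rank. Write $R$ as a filtered colimit of smooth algebras. By continuity of cohomology, the value in question is $H^i(X_R,M_R)$, where $M_R$ is the colimit sheaf on the small site of $X_R$.

A local section of $M_R$ is supported on a scheme which is quasi-finite over $R$, and such a scheme has finitely many points. Let $y\in X_R$ be the image of one of them and let $\mathfrak p$ be its image in $\Spec R$. The extension $\kappa(y)/\kappa(\mathfrak p)$ is finite. Since $R$ is henselian, the integral closure $R'$ of $R/\mathfrak p$ in $\kappa(y)$ is a valuation ring. By properness, $y$ extends to a map $\Spec R'\to X_R$. This map is integral, so its image is the closure of $y$. That closure is thus quasi-finite and proper over $R$, hence finite.

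It follows that $M_R$ is the filtered union of its subsheaves of sections supported on closed subschemes which are finite over $R$. These subschemes are finite disjoint unions of henselian local schemes, so the subsheaves have no higher cohomology.
\end{proof}

\subsection{Comparison with motivic sections}

The following estimate is of the kind used in Morel's proof of the stable connectivity theorem \cite{Mor05}.

\begin{lemma}\label{lem:shift}
Let $M$ be a presheaf of complexes on $\calC$. Assume that, for all $j$, the stalks of $\Sing M$ at points of codimension $j$ are $(c-j)$-connective. Then $\Lambda M$ is $(c-n)$-connective.
\end{lemma}
\begin{proof}
The functor $R\Gamma$ preserves colimits and $\AAA$-homotopies, so $\Lambda M\simeq\Lambda\Sing M$. Let $K/k$ be a finitely generated field. On $X\times\Delta^q_K$, the $i$th homology sheaf of $\Sing M$ has nonzero stalks only in codimension at least $c-i$. Its cohomology therefore vanishes above degree $n+q-c+i$ by \cite[1.2.5]{KS}. Hence $(R\Gamma\Sing M)(\Delta^q_K)$ is $(c-n-q)$-connective, and the realization over $q$ is $(c-n)$-connective. By (A3), connectivity can be tested on fields.
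\end{proof}

\begin{proposition}\label{prop:scan}
Let $A$ be an $(n+2)$-connected reduced simplicial set. Then
\[
L\Gamma(\calG\wedge A)\longrightarrow p_*L(\calT\wedge A)
\]
is a $(c(\ell)-n-1)$-connected map between simply connected motivic spaces.
\end{proposition}
\begin{proof}
For a pointed set $B$, let $\gamma_1\supseteq\gamma_2\supseteq\cdots$ be the lower central series of the Kan loop group of $B\wedge A$. Taking classifying complexes, put
\[
\Theta_i(B)=\overline W(\gamma_1/\gamma_i),\qquad M_i(B)=\overline W(\gamma_i/\gamma_{i+1}).
\]
Then $\Theta_1=*$, each $M_i(B)$ is a simplicial abelian group, and there are natural fiber sequences $M_i\to\Theta_{i+1}\to\Theta_i$. By the connectivity theorem of Curtis \cite{Cur}, all these spaces are $(n+2)$-connected, and the connectivity of $B\wedge A\to\Theta_i(B)$ tends to infinity with $i$, uniformly in $B$.

These functors of $B$ preserve filtered colimits, injections, and the one-point set. We apply them to sheaves and sheafify. They then commute with stalks and preserve punctual sheaves. By Lemma \ref{lem:stalk}, (A1), and (A2), we obtain fiber sequences of simply connected spaces
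\[
L\Gamma M_i(\calG)\to L\Gamma\Theta_{i+1}(\calG)\to L\Gamma\Theta_i(\calG),
\]
and the maps from $L\Gamma(\calG\wedge A)$ to this tower are increasingly connected. Zariski locally on $X$, the sheaf $\calT$ is pulled back from $k$, so (A1)--(A3) apply to $\Theta_i(\calT)$ and $M_i(\calT)$. By Lemma \ref{lem:sections}, the same statements therefore hold for the tower $p_*L\Theta_i(\calT)$ under $p_*L(\calT\wedge A)$.

It remains to compare the fibers of the two towers. By (A3) and Lemma \ref{lem:cdh}, the map between them is obtained by applying $\Omega^\infty$ to
\[
\Lambda M_i(\calG)\longrightarrow\Lambda M_i(\calT).
\]
Since $\Lambda$ only depends on the associated sheaf, we may here form the quotients and apply $M_i$ on presheaves. Then $\Sing$ commutes with both operations. At a point of codimension $j$, the map $\Sing(\calF_\ell/\calF_0)\to\Sing(\calF/\calF_0)$ is a cobase change of the map of Lemma \ref{lem:general}, so it is $(c(\ell)-j-1)$-connected.

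The degreewise extension of $M_i$ to simplicial sets preserves weak equivalences \cite[Proposition 4.9]{BF}. It therefore preserves $q$-connected maps, because up to weak equivalence these are bijective in degrees at most $q$. Thus Lemma \ref{lem:shift} applies to the cone of $M_i(\calG)\to M_i(\calT)$ with $c=c(\ell)$. This proves the assertion for the fibers. Induction on $i$ finishes the proof.
\end{proof}

\section{The h-principle for algebraic sections}\label{sec:h}

The goal of this section is to prove Theorem \ref{thm:h}. We view a finite dimensional space $V$ of sections as an affine space. We will use the following dimension count several times.
\begin{equation}\label{eq:count}
\parbox{0.85\textwidth}{If $V$ is $q$-separating, then the sections $s$ for which $Z(s)$ has at least $q$ geometric points lie in a closed subset of $V$ of codimension at least $3q$.}
\end{equation}
Indeed, each of $q$ distinct points imposes at least $n+3$ conditions and moves in dimension $n$.

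\subsection{Labeled sections}\label{sec:labels}

For a set $B$, let $\calE(B)(S)$ be the set of pairs $(s,\lambda)$, where $s\in\Gamma\calF_\ell(S)$ and $\lambda\colon Z(s)\to B$ is locally constant. For a simplicial set $A$, we define $\calE(A)$ degreewise. If $S$ is henselian local, then
\begin{equation}\label{eq:E}
\calE(A)(S)=\coprod_{s\in\Gamma\calF_\ell(S)}A^{P(s)},
\end{equation}
where $P(s)$ is the finite set of closed points of $Z(s)$. The set $P(s)$ depends only on the closed fiber. It is unchanged by field extensions in which the smaller field is algebraically closed. Comparing stalks, we see that $\calE(A)$ is a simplicial \'etale sheaf over $H^0(X,F)$ in the sense of Section \ref{sec:codim}. Its restriction to $U$ is $U$ in every degree. If $F$ is globally generated, then $L\calE(A)$ is simply connected by \eqref{eq:count} and Lemma \ref{lem:codim}.

Let $F_A$ be the sheaf on $\Sm_X$ defined in the same way with no condition on $s$. It is the pushout of
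\[
F\setminus Z\longleftarrow(F\setminus Z)\times A\longrightarrow F\times A,
\]
so it is motivically equivalent to the fiberwise join $(F\setminus Z)*A$. By Lemma \ref{lem:codim} and (A3), the space $L(\bbA^\rho\setminus Z_0)$ is $(n+1)$-connected. Hence so is $LF_A$, and $\Sec(A)=p_*LF_A$ is simply connected. There is a natural map
\[
h_A\colon L\calE(A)\longrightarrow\Sec(A).
\]
Both sides preserve weak equivalences in $A$, and $h_\emptyset$ is the map of Theorem \ref{thm:h}.

If $A$ is pointed, then $F_*=F$ is contractible over $X$ and $F_A/F_*=\calT\wedge A$. In this case $h_A$ factors as
\begin{equation}\label{eq:factor}
L\calE(A)\longrightarrow L\Gamma(\calG\wedge A)\longrightarrow p_*L(\calT\wedge A)\simeq\Sec(A).
\end{equation}
The first map remembers the germ of $s$ along those components of $Z(s)$ whose label is not the base point.

\subsection{From sections to germs}

We compare sections and germs through their first order neighborhoods. This follows the comparison of equational and normal framings in \cite[\S2.2]{EHKSY}.

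\begin{proposition}\label{prop:germs}
Fix $\ell$ and $q$. If $H^0(X,F)$ is $d$-separating for a sufficiently large $d$, depending only on $n$, $\ell$, and $q$, then for every set $T$ the cofiber of
\[
\Ch(\calE(T_+))\longrightarrow\Ch(\Gamma(\calG\wedge T_+))
\]
is $\min(3q,c(\ell)-n)$-connective.
\end{proposition}
\begin{proof}
Let $W\subseteq X$ be open and let $b\le\infty$. Call a closed subscheme $C\subseteq W\times S$ \emph{$b$-bounded} if it is finite over $S$ and its geometric fibers have total length at most $b$ and local lengths at most $\ell$. We define three presheaves.
\begin{itemize}
\item $\calN_W^b(S)$ is the set of triples $(C,\lambda,\sigma)$. Here $C$ is $b$-bounded with ideal $I$, the map $\lambda\colon C\to T$ is locally constant, and $\sigma$ is a section of $F$ over $V(I^2)$ with $\sigma^{-1}(Z)=C$.
\item For a finite dimensional $V\subseteq H^0(W,F)$, the set $\calE_V^b(S)$ consists of the triples $(C,\lambda,s)$ with $C$ and $\lambda$ as before, $s\in V(S)$, and $C$ open and closed in $Z(s)$. As for \eqref{eq:E}, this is an \'etale sheaf over $V$.
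\item A section of $\Gamma(\calG\wedge T_+)$ consists of its support $C$, a labeling of $C$, and compatible germs $s$ along $C$. The schemes $Z(s)$ glue to a scheme structure on $C$. Let $\Gamma^b$ be the subpresheaf on which $C$ is $b$-bounded.
\end{itemize}

Let $b$ be finite. We claim that restriction to $V(I^2)$ gives motivic equivalences
\begin{equation}\label{eq:normal}
\Gamma^b\to\calN_X^b\qquad\text{and}\qquad\calE_V^b\to\calN_W^b,
\end{equation}
provided in the second case that $V$ is sufficiently separating in terms of $n$ and $b$. Consider a point $(C,\lambda,\sigma)$ of the target over $S$. By Nakayama's lemma, any lift $s$ of $\sigma$ satisfies $Z(s)=C$ near $C$. So the fiber over this point consists of all lifts of $\sigma$, to a germ in the first case and to an element of $V$ in the second. Lifts exist Zariski locally on $S$. In the first case this is because $C$ locally has an affine neighborhood. In the second case it follows from Nakayama's lemma, since the fibers of $V(I^2)$ have length bounded in terms of $n$ and $b$. Linear interpolation contracts the presheaf of lifts onto any chosen lift. This proves the claim.

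Now take $b=\ell q$ and $b'\ge b$. The inclusion $\calE_V^b\subseteq\calE_V^{b'}$ is an equality over the sections for which $Z(s)$ has fewer than $q$ geometric points. By \eqref{eq:count} and Lemma \ref{lem:codim}, it has $3q$-connective cofiber after applying $\Ch$.

If $W$ is affine, then $H^0(W,F)$ contains arbitrarily separating subspaces. So for finite $b'$, the same estimate holds for $\calN_W^b\subseteq\calN_W^{b'}$ by \eqref{eq:normal}. Let $W_0,\dots,W_{nb'}$ be the complements of general hyperplane sections of $X$. Any $b'$ geometric points lie in one of them. Hence the $\calN_{W_i}^{b'}$ form an open cover of $\calN_X^{b'}$ whose intersections are of the same form, and similarly for $b$. Taking colimits, the estimate holds for $\calN_X^b\subseteq\calN_X^{b'}$. By \eqref{eq:normal}, it then holds for $\Gamma^b\subseteq\Gamma^\infty=\Gamma(\calG\wedge T_+)$.

Finally, let $V=H^0(X,F)$. By \eqref{eq:normal}, the map $\calE_V^b\to\Gamma^b$ is a motivic equivalence. So $\Ch(\calE_V^\infty)\to\Ch(\Gamma^\infty)$ has $3q$-connective cofiber. The subsheaf $\calE(T_+)\subseteq\calE_V^\infty$ is the restriction to the open set $\Gamma\calF_\ell\subseteq V$. Once $V$ generates the $\ell$-jets, the complement of this set has codimension at least $c(\ell)-n$. Another application of Lemma \ref{lem:codim} finishes the proof.
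\end{proof}

\subsection{Removing the labels}

\begin{proof}[Proof of Theorem \ref{thm:h}]
Consider the following statement for $a\ge-2$.
\begin{itemize}
\item[$(*_a)$] For every $N$ and all sufficiently large $\ell$ there is a $d$ such that, if $H^0(X,F)$ is $d$-separating, then $h_A$ is $N$-connected for all $a$-connected $A$.
\end{itemize}
The theorem follows from $(*_{-2})$ with $A=\emptyset$. To prove $(*_{n+2})$, we may assume that $A$ is reduced. The first map in \eqref{eq:factor} is then highly connected by Proposition \ref{prop:germs} and the Hurewicz theorem in (A3). The second is highly connected by Proposition \ref{prop:scan}. In both cases we use Lemma \ref{lem:toug}.

We now deduce $(*_a)$ from $(*_{a+1})$. Let $A$ be $a$-connected and let $I$ be a set with $m$ elements. For $T\subseteq I$, let $A*T$ be the union of $|T|$ cones on $A$. Then $A*\emptyset=A$, and $A*T$ is $(a+1)$-connected for $T\ne\emptyset$. We obtain a map of $I$-cubes $h_{A*T}$, pointed by a chosen element of $U(k)$. We estimate the total fibers of the two cubes.

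Let $\emptyset\neq I'\subseteq I$. The cube $T\mapsto A*T$ is strongly cocartesian. Hence the total cofiber of $T\mapsto\Sigma^\infty_+(A*T)^P$ over the subsets of $I'$ vanishes if $|P|<|I'|$. By \eqref{eq:count}, \eqref{eq:E}, and Lemma \ref{lem:codim}, the total cofiber of $T\mapsto\Ch(\calE(A*T))$ over the subsets of $I'$ is $3|I'|$-connective once $d\ge m$. By Lemma \ref{lem:cube}, the total fiber of $L\calE(A*T)$ is $m$-connected.

Locally on $X$, the cube $LF_{A*T}$ is pulled back from the cube $L((\bbA^\rho\setminus Z_0)*A*T)$. The latter is strongly cocartesian in $\Ho(k)$, and its edges have $3$-connective stable cofibers. So its total fiber is $m$-connected by Lemma \ref{lem:cube}. The base point does not matter here, since the spaces are connected. By Lemma \ref{lem:sections}, the total fiber of $\Sec(A*T)$ is $(m-n)$-connected.

Let $Y_T$ be the fiber of $h_{A*T}$. We conclude that the fiber of $Y_\emptyset\to\lim_{T\ne\emptyset}Y_T$ is $(m-n-1)$-connected. Take $m=N+n+1$. By $(*_{a+1})$, we may assume that $Y_T$ is $(N+m)$-connected for all $T\ne\emptyset$. Then the limit is $N$-connected, and so is $Y_\emptyset$. Since $\Sec(A)$ is connected, this proves $(*_a)$.
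\end{proof}

\section{Vector bundles}\label{sec:bundles}

We now prove Theorem \ref{thm:main}. Let $\Vect_r$ be the stack on $\Sm_X$ of rank $r$ bundles with determinant $\calL$. Then $\Bun_r=p_*\Vect_r$. Since $\mathrm{B}\mathbb{G}_m$ is a motivic space, (A4) gives $\Mot_r=p_*L\Vect_r$. We use the same notation for other fixed determinants.

Fix a very ample line bundle $\calO(1)$, and put $Q=\calO(-t)^{n+1}$ for $t>0$. A general map $Q\to\calO$ is surjective. We choose one and denote its kernel by $Q'$. Multiplying the extension class by the coordinate of $\AAA$ gives a concordance
\begin{equation}\label{eq:Q}
Q\sim Q'\oplus\calO.
\end{equation}

\subsection{Stabilization and concordance classes}

\begin{lemma}\label{lem:stable}
The map $\colim_r L\Bun_r\to\colim_r\Mot_r$, with transition maps $-\oplus\calO$, is an equivalence.
\end{lemma}
\begin{proof}
By (A4), it suffices to prove this without fixing the determinant. Let $S$ be smooth, affine, and connected. Let $\mathcal V$ be the realization of the groupoids of all vector bundles on $X\times S\times\Delta^\bullet$. It is an $E_\infty$-monoid under direct sum.

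The Rees construction is a functorial $\AAA$-homotopy from a filtered bundle to its associated graded. Hence the map from the bar construction for $\oplus$ to Waldhausen's $S_\bullet$-construction is degreewise an $\AAA$-homotopy equivalence, as in \cite[\S10]{Gra}. So the group completion of $\mathcal V$ is $|K(X\times S\times\Delta^\bullet)|\simeq K(X\times S)$.

Every bundle on $X\times S$ is a quotient of a sum of copies of some $\calO(-t)$, and $\calO(-t)$ is a subbundle of $\calO^{n+1}$. Hence every element of $\pi_0\mathcal V$ is a summand of a multiple of $\calO$. The cyclic permutation of $\calO^3$ is a product of elementary matrices, so it is trivial in $\pi_1\mathcal V$. By \cite[Proposition 5.1]{BEH}, the group completion of $\mathcal V$ is therefore the telescope of $-\oplus\calO$. The lemma follows because $\mathbb Z\times\BGL$ represents $K$-theory \cite[\S4.3]{MV}.
\end{proof}

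The next result is not needed later, but its proof is the model for the general argument.

\begin{proposition}\label{prop:naive}
For $r\ge2n+1$, the concordance classes of rank $r$ bundles on $X$ correspond bijectively to the classes of rank $r$ in $K_0(X)$, and hence to $[X,\BGL_r]^{\AAA}$.
\end{proposition}
\begin{proof}
By the preceding proof, the first bijection follows if $-\oplus\calO$ is bijective on concordance classes of rank $r\ge 2n+1$. The noninjective linear maps $k^{n+1}\to k^r$ have codimension $r-n>n$. So for large $t$, a general map $Q\to E$ to a given rank $r$ bundle is a subbundle. By \eqref{eq:Q} we get
\[
E\sim Q\oplus E/Q\sim Q'\oplus E/Q\oplus\calO.
\]
This proves surjectivity.

Suppose that $E_0\oplus\calO\sim E_1\oplus\calO$. For large $t$, choose subbundles $Q$ in $E_0$, in $E_1$, and in the intermediate bundles on $X$ of the concordance. Since $r+1-n>n+1$, general extensions of these maps over the copies of $X\times\AAA$ are subbundles. Hence $E_0/Q\oplus\calO\sim E_1/Q\oplus\calO$, and adding $Q'$ gives $E_0\sim E_1$.

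The second bijection follows by obstruction theory, since $\BGL_r\to\BGL$ is $r$-connected and $r>n$.
\end{proof}

\subsection{Negative subbundles in families}\label{sec:split}

Let $r\ge2n+3$. Let $\calP_r$ be the stack on $\Sm_X$ of bundles $E\in\Vect_r$ with a subbundle $Q\to E$. Put $P_r=p_*\calP_r$ and $D_r=p_*L\calP_r$. Forgetting the subbundle gives a commutative square
\begin{equation}\label{eq:square}
\vcenter{\xymatrix{P_r\ar[r]\ar[d]&D_r\ar[d]\\ \Bun_r\ar[r]&\Mot_r}}
\end{equation}
which is compatible with $-\oplus\calO$. The map $Q\oplus-\colon\Vect_{r-n-1}\to\calP_r$ is an $\AAA$-homotopy equivalence, with inverse $E\mapsto E/Q$. So after applying $L$, the vertical maps in \eqref{eq:square} are identified with the maps $Q\oplus-$ from rank $r-n-1$ to rank $r$.

Locally on $X$, the map $L\calP_r\to L\Vect_r$ is $L\BSL_{r-n-1}\to L\BSL_r$. Its fiber is the localization of the Stiefel variety \cite[\S2.2]{AHW2}, which is $(n+1)$-connected. Consequently its pullback along a bundle $E$ is $L\Inj(Q,E)$, where $\Inj(Q,E)$ is the scheme of fiberwise injective maps.

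\begin{lemma}\label{lem:tower}
The map $D_r\to\Mot_r$ is the limit of a tower of motivic spaces $D^j$, for $j\ge n+1$, with $D^{n+1}=\Mot_r$. For $j\ge n+2$, the space $D^j$ is the fiber of a map $D^{j-1}\to H_j$, where $H_j\in\Ho(k)$ is $(j-n)$-connected. The connectivity of $D_r\to D^j$ tends to infinity, and $D_r\to\Mot_r$ is surjective on the components of stalks.
\end{lemma}
\begin{proof}
The sheaves $L\calP_r$ and $L\Vect_r$ on $\Sm_X$ are simply connected. So the Moore--Postnikov tower of the map between them consists of principal fibrations, classified by maps to $K(A_j,j+1)$ for $j\ge n+2$. Locally on $X$, the sheaf $A_j$ is a homotopy sheaf of the Stiefel variety, so it is strictly $\AAA$-invariant. Apply $p_*$ and put $H_j=p_*K(A_j,j+1)$. Its connectivity is given by Lemma \ref{lem:sections}. The tower converges on every henselian local scheme $S$ of a smooth variety, since $X\times S$ has finite dimension. This gives the last two assertions.
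\end{proof}

Let $S_0$ be a henselian local scheme of a smooth variety and let $\xi\in\Mot_r(S_0)$. From now on we work with presheaves on $\Sm_{S_0}$. Let $\Phi(\xi)$ be the fiber of $\Bun_r\to\Mot_r$ over $\xi$. It is the increasing union of the subpresheaves $\Phi_m(\xi)$ of families whose members are $m$-regular in the sense of Castelnuovo and Mumford.

By Lemma \ref{lem:tower}, $\xi$ has a lift $\eta\in D_r(S_0)$. Let $\Psi(\eta)$ be the fiber of $P_r\to D_r$ over $\eta$, and let $\Psi_m(\eta)$ be the preimage of $\Phi_m(\xi)$. In the next statement we use the $N$-equivalences of Section \ref{sec:trunc}.

\begin{proposition}\label{prop:key}
Fix $r$, $m$, and $N$. If $t$ is sufficiently large, then $\Psi_m(\eta)\to\Phi_m(\xi)$ is an $N$-equivalence for every $\xi$ and every lift $\eta$.
\end{proposition}
\begin{proof}
The class of $N$-equivalences is closed under colimits. So it suffices to treat the pullback $\Psi_S\to S$ along a map $S\to\Phi_m(\xi)$ with $S\in\Sm_{S_0}$. Such a map gives a family $E$ of $m$-regular bundles and an identification of $E$ with $\xi$ in $\Mot_r(S)$. For $t\ge m$, the maps $Q\to E$ are parametrized by a vector bundle over $S$ whose formation commutes with base change. Let $U_E$ be the open subscheme of subbundles. Put
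\[
G=D_r\times_{\Mot_r}S,\qquad G^j=D^j\times_{\Mot_r}S.
\]
The lift $\eta$ gives sections of $G$ and $G^j$, and $\Psi_S=U_E\times_GS$. Put $\Psi_S^j=U_E\times_{G^j}S$. By Lemma \ref{lem:tower}, the map of sheaves $\Psi_S\to\Psi^j_S$ is highly connected for large $j$, and hence an $N$-equivalence. By Lemma \ref{lem:points}, it now suffices to show that $s^*L\Psi_S^j$ is $N$-connected for every point $s\in S$.

We first identify this space. The map $G^i\to G^{i-1}$ is a torsor under the connected group $\Omega H_i$. A section of such a torsor is, Nisnevich locally on the total space, a projection with fiber $\Omega^2H_i$. The section $S\to G^i$ factors as
\[
S\to S\times_{G^{i-1}}G^i\to G^i,
\]
where the first map is a section of a torsor and the second is a pullback of $S\to G^{i-1}$. By induction, $\Psi^j_S\to U_E$ is a finite composite of locally trivial fibrations whose fibers are pulled back from $k$. Hence $\Psi_S^j$, viewed as a sheaf on all essentially smooth $k$-schemes over $S$, is a colimit of smooth $S$-schemes. Its formation therefore commutes with pullback to $s$. By (A4), the space $s^*L\Psi_S^j$ is thus a fiber of the composite
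\[
LU_{E_s}\longrightarrow G_s=p_*L\Inj(Q,E_s)\longrightarrow G^j_s,
\]
where $G_s$ and $G_s^j$ are the fibers of $D_r$ and $D^j$ over $E_s\in\Mot_r(\kappa(s))$.

The second map is highly connected for large $j$. The bundle $E_s(m)$ is globally generated, so the sections of $\mathcal Hom(Q,E_s)$ are $(t-m)$-separating. The noninjective maps have codimension $r-n\ge n+3$. By Theorem \ref{thm:h}, the first map is $(N+1)$-connected once $t$ exceeds a bound which is independent of $E$ and $s$. This finishes the proof.
\end{proof}

\subsection{Cancellation of a trivial summand}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By (A4), the fiber of $(L\Bun_r)(S_0)\to\Mot_r(S_0)$ over $\xi$ is $(L\Phi(\xi))(S_0)$. Since equivalences are detected on stalks, we have to show that $L\Phi(\xi)$ is contractible.

Fix $N$, and let $m$ be so large that $\calO$ is $m$-regular. Choose $t$ as in Proposition \ref{prop:key} for both ranks $r$ and $r+1$, and choose a lift $\eta$ of $\xi$. By \eqref{eq:Q}, the map $Q\oplus-$ is homotopic to the composite of $-\oplus\calO$ and $Q'\oplus-$. This homotopy is compatible with the maps $L\Bun\to\Mot$, because it is induced by one bundle on $X\times\AAA$. Passing to fibers, we find that $L\Psi(\eta)\to L\Phi(\xi)$ factors through $L\Psi(\eta\oplus\calO)$. We obtain a diagram
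\[
\xymatrix{
\Psi_m(\eta)\ar[r]\ar[d]&\Psi_m(\eta\oplus\calO)\ar[r]\ar[d]&L\Phi(\xi)\\
\Phi_m(\xi)\ar[r]&\Phi_m(\xi\oplus\calO)&
}
\]
in which the top row is homotopic to $\Psi_m(\eta)\to\Phi_m(\xi)\to L\Phi(\xi)$. The vertical maps are $N$-equivalences. Hence $L_N\Phi_m(\xi)\to L_N\Phi(\xi)$ factors through $L_N\Phi_m(\xi\oplus\calO)$.

This holds for all large $m$, and $L_N$ commutes with filtered colimits. So for every $S\in\Sm_{S_0}$, the map
\[
(L_N\Phi(\xi))(S)\longrightarrow(L_N\Phi(\xi\oplus\calO))(S)
\]
is injective on components and on all homotopy groups, and its source is nonempty if its target is. The same is true with $\xi\oplus\calO^a$ in place of $\xi$. By Lemma \ref{lem:stable}, the colimit of the $L\Phi(\xi\oplus\calO^a)$ is contractible. It follows that $L_N\Phi(\xi)$ is contractible.

Pullback functors preserve $N$-equivalences. So for every $s\in S_0$, the space $L_Ns^*L\Phi(\xi)$ is contractible for all $N$. By Lemma \ref{lem:null}, $s^*L\Phi(\xi)$ is contractible. By (A4), so is $L\Phi(\xi)$.
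\end{proof}

\appendix

\section{Facts about motivic localization}\label{sec:appendix}

\subsection{Results from the literature}\label{sec:facts}

We write $\Lst$ for the motivic localization of presheaves of spectra, and $\Ch(Y)=\Lst\Sigma^\infty_+Y$. Except in (A4), the base is a field of characteristic zero.

\begin{enumerate}
\item[(A1)] The functor $L$ preserves $q$-connected sheaves. The sheaf $\pi_1$ of a pointed motivic space is strongly $\AAA$-invariant, and the higher homotopy sheaves are strictly $\AAA$-invariant. The truncations of a connected motivic space are motivic. A motivic space is $q$-connected if its values on finitely generated fields are. See \cite[Chapter 6]{Mor12} and \cite[\S6.1]{Mor05}.
\item[(A2)] The functor $L$ preserves fiber sequences of pointed sheaves with simply connected base. See \cite[Theorem 6.53]{Mor12} and \cite[\S2.3]{AWW}.
\item[(A3)] On sheaves of spectra we have $\Lst=\Sing$. This functor preserves connectivity, and the connectivity of an $\AAA$-invariant sheaf of spectra can be tested on fields \cite{Mor05}. With (A1) and (A2) this has two standard consequences. First, $L\Omega^\infty M\simeq\Omega^\infty\Lst M$ if $M$ is $1$-connective. Second, a map $f$ of simply connected motivic spaces is $(q-1)$-connected if the cofiber of $\Ch(f)$ is $q$-connective.
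\item[(A4)] Let $S$ be noetherian of finite dimension. The functor $L$ commutes with pullback along maps in $\Ho(S)$ \cite[Proposition 3.15]{Hoy}. The functors $s^*$ for $s\in S$ are jointly conservative \cite[Proposition B.3]{BH}. If $i$ is a closed immersion with open complement $j$, then $i_*i^*Y$ is the pushout of $j_\sharp(*)\leftarrow j_\sharp j^*Y\to Y$ \cite[\S3, Theorem 2.21]{MV}, and $i_*$ preserves colimits of pointed motivic spaces.
\item[(A5)] A presheaf of abelian groups on $\Sm_k$ is annihilated by $\Lst$ if it vanishes on all henselian valuation rings of finite rank containing $k$. Indeed, such rings are filtered colimits of smooth algebras \cite{Zar}, and they detect whether the associated cdh sheaf vanishes \cite{GK}. A presheaf with vanishing cdh sheaf is $\AAA$-acyclic by Voevodsky's comparison theorem \cite[\S4]{Voe}.
\end{enumerate}

\begin{lemma}\label{lem:sections}
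If $Y\in\Ho(X)$ is $q$-connected, then $p_*Y$ is $(q-n)$-connected.
\end{lemma}
\begin{proof}
For a field $K$, the Nisnevich site of $X_K$ has homotopy dimension at most $n$. So $Y(X_K)$ is $(q-n)$-connected, and (A1) applies.
\end{proof}

\subsection{Codimension estimates}\label{sec:codim}

Let $V$ be a smooth scheme. By an \emph{\'etale sheaf} over $V$ we mean a sheaf over $V$ which is extended from the small Nisnevich site of $V$. It is a colimit of \'etale $V$-schemes. The functor $W\mapsto\Ch(W)$ extends by colimits to sheaves of spectra on the small site.

\begin{lemma}\label{lem:codim}
Let $B\subseteq V$ be closed of codimension at least $c$.
\begin{enumerate}
\item The functor $\Ch$ sends a connective sheaf of spectra on the small site which vanishes off $B$ to a $c$-connective object.
\item Let $V$ be an affine space and $c\ge3$. Let $\calE$ be a simplicial \'etale sheaf whose restriction to $U=V\setminus B$ is $U$ in every degree. Then $L\calE$ is simply connected.
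\end{enumerate}
\end{lemma}
\begin{proof}
(1) Such a sheaf is built by colimits from the suspension spectra of $W/(W\setminus B_W)$ with $W$ \'etale over $V$. Stratify $B_W$ by smooth schemes. By homotopy purity, this quotient is filtered by Thom spaces of rank at least $c$, and these are $c$-connective.

(2) Let $e\in\calE_0(K)$ lie over $s\in V(K)$. A general line through $s$ meets $B$ at most in $s$. The germ of $e$ glues with the unique section over the rest of the line, so $e$ is joined to a point of $U(K)$. Any two points of $U(K)$ are joined by a chain of two lines in $U$. Since $\calE\to L\calE$ is surjective on components of stalks, $L\calE$ is connected by (A1).

Let $\pi=\pi_1L\calE$. Removing a subset of codimension at least $3$ from a smooth scheme changes neither $H^0(-,\pi)$ nor $H^1(-,\pi)$ \cite[\S2.2]{Mor12}. The map $U\to\calE$ is a colimit of such open immersions. Hence $\calE$, $U$, and $V$ have the same space of maps to $\mathrm B\pi$. So the canonical map $L\calE\to\mathrm B\pi$ is null, and $\pi$ is trivial.
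\end{proof}

\subsection{Cubes of motivic spaces}

\begin{lemma}\label{lem:cube}
Let $(Y_T)_{T\subseteq I}$ be a cube of pointed simply connected motivic spaces with $|I|=m$. Assume that for every nonempty $I'\subseteq I$, the total cofiber $C_{I'}$ of $(\Ch(Y_T))_{T\subseteq I'}$ is $3|I'|$-connective. Then the total fiber of $(Y_T)$ is $m$-connected.
\end{lemma}
\begin{proof}
Apply the Goodwillie tower of the identity stalkwise. Its $j$th layer at $Y$ is $\Omega^\infty(\partial_j\wedge(\Sigma^\infty Y)^{\wedge j})_{h\Sigma_j}$, where $\partial_j$ is a wedge of spheres of dimension $1-j$. For simply connected $Y$, the connectivity of the map from $Y$ to the $j$th stage tends to infinity uniformly \cite{Goo,Joh}. By (A1)--(A3), applying $L$ gives a tower with the same convergence, whose layers are $\Omega^\infty\Lst$ of these spectra. So it suffices to show that the total fiber of each layer is $m$-connected.

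Put $C_\emptyset=\Lst\Sigma^\infty Y_\emptyset$. Then every $C_{I'}$ is $(1+2|I'|)$-connective. The cube $\Lst\Sigma^\infty Y_T$ has a finite filtration whose quotients are the cubes with value $C_{I'}$ for $T\supseteq I'$ and value $0$ otherwise. Hence the total cofiber of its $j$th smash power is filtered by the objects $C_{I_1}\wedge\dots\wedge C_{I_j}$ with $I_1\cup\dots\cup I_j=I$. These are $(j+2m)$-connective. The total cofiber of the $j$th layer of spectra is thus $(1+2m)$-connective, and its total fiber is $(1+m)$-connective.
\end{proof}

\subsection{Truncated motivic spaces}\label{sec:trunc}

Let $S$ be essentially smooth over $k$, noetherian, and of finite dimension. Let $L_N$ be the localization of presheaves on $\Sm_S$ onto the $N$-truncated motivic spaces. We call the maps which it inverts \emph{$N$-equivalences}. They include the motivic equivalences and the $(N+1)$-connected maps of sheaves.

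The functors $f^*$, and $f_\sharp$ for smooth $f$, preserve $N$-equivalences, since their right adjoints preserve truncated objects. Filtered colimits of $N$-truncated motivic spaces are again $N$-truncated motivic spaces. Hence $L_N$ commutes with filtered colimits and with restriction to the local schemes of $S$.

\begin{lemma}\label{lem:points}
Let $Y\in\Ho(S)$ and $N\ge0$. If $s^*Y$ is $N$-connected for all $s\in S$, then $Y\to *$ is an $N$-equivalence.
\end{lemma}
\begin{proof}
We use induction on $\dim S$ and may assume that $S$ is local. Let $i$ be the inclusion of the closed point and $j$ that of its complement. By induction, $j^*Y\to *$ is an $N$-equivalence. By (A4), so is $Y\to i_*i^*Y$.

The $N$-connected space $i^*Y$ has a base point. It is a colimit of pointed $(N+1)$-fold suspensions, by the bar resolution for $\Sigma^{N+1}$ and $\Omega^{N+1}$. By (A4), the same holds for $i_*i^*Y$. Hence $L_Ni_*i^*Y$ is contractible.
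\end{proof}

\begin{lemma}\label{lem:null}
Let $Y$ be a motivic space over a field of characteristic zero. If $L_NY$ is contractible for all $N$, then so is $Y$.
\end{lemma}
\begin{proof}
By (A1), it suffices to show that $Y(K)$ is connected for every finitely generated field $K$. Then $Y$ is connected, and its truncations are the spaces $L_NY$.

We follow the argument of \cite{BRS}. Let $G_0$ be the sheaf $\pi_0Y$, and let $G_{i+1}$ be the sheaf quotient of $G_i$ by naive homotopies. The colimit of the $G_i$ is $L_0Y$ by \cite[Theorem 2.13]{BHS}. We show by induction that $\pi_0(Y(K))\to G_i(K)$ is bijective for all $K$.

Assume that this holds for $i$. A section of $G_i$ over $\bbA^1_K$ lifts to $Y$ on a dense open set, and on the henselizations at the finitely many remaining points. By assumption, these lifts are homotopic over the fraction fields of the henselizations. So they glue to a point of $Y(\bbA^1_K)$. Since $Y$ is $\AAA$-invariant, the section takes the same value at $0$ and at $1$. Hence $G_i(K)=G_{i+1}(K)$.
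\end{proof}

\end{document}
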